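\documentclass[10pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newcommand{\supp}{\mathrm{supp}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{On the convergence of Pad\'e approximants to divergent series\\ with branch points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Stieltjes' theorem on diagonal Pad\'e approximants admits divergent series but requires a positive measure. Stahl's theorem admits arbitrary branch points but requires a convergent series. We prove a theorem which admits divergence and branch points at the same time. It applies to multivalued functions with a polar set of singularities whose jump near infinity lies on a line and does not oscillate. The approximants converge in capacity to a branch of the function if and only if the moment problem associated with the jump is determinate. We find the domain of convergence, the exact rate, and the limit distribution of the zeros of the denominators. As an application, Pad\'e approximants are shown to sum a large class of divergent solutions of differential equations.
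\end{abstract}

\section{Introduction}

Let
\begin{equation}\label{series}
f(z)\sim\sum_{\nu\ge0}\frac{c_\nu}{z^{\nu+1}}
\end{equation}
be a formal series with complex coefficients, and fix an integer $\ell\ge0$. For every $n\ge\ell$ one can find polynomials $P_n,Q_n$ such that:
\begin{itemize}
\item $\deg Q_n\le n,\quad Q_n\not\equiv0$,
\item $(Q_nf-P_n)(z)=\mathcal O(1/z^{n+1-\ell})$ in the sense of formal series.
\end{itemize}
Set $\pi_n=P_n/Q_n$. For $\ell=0$ this is the $n$th diagonal Pad\'e approximant. For $\ell\ge1$ it is called an incomplete approximant and is no longer unique. Any choice is allowed below, except that we take real polynomials when the $c_\nu$ are real.

Suppose first that the $c_\nu$ are the moments of a positive measure $s$ on $\R$, so that \eqref{series} is the expansion of the Cauchy transform
\[
\widehat s(z)=\int\frac{ds(x)}{z-x}.
\]
By the work of A.A. Markov, T.J. Stieltjes \cite{Sti} and H. Hamburger, the diagonal approximants converge to $\widehat s$ in $\C\setminus\R$ whenever the moment problem is determinate, although \eqref{series} may diverge everywhere (see \cite{Akh}). A.A. Gonchar \cite{Gon} and, for unbounded supports, G. L\'opez Lagomasino \cite{Lop} allowed a rational function to be added to $\widehat s$. Incomplete approximants of $\widehat s$ were treated in \cite{BL} under Carleman's condition. From that result, L\'opez Lagomasino and S. Medina Peralta \cite{LM} derived Markov and Stieltjes theorems for type I Hermite-Pad\'e approximants of Nikishin systems. In all these papers the approximated functions are meromorphic off the real line.

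Suppose next that \eqref{series} converges and that its sum is a multivalued function which can be continued along every path avoiding a compact polar set (a set of logarithmic capacity zero). H. Stahl \cite{St1,St2} proved that the approximants converge in capacity in a domain whose boundary has a symmetry property. No positivity is needed. See \cite{Kom} for a corrected proof of the existence of the domain, and \cite{AY} for strong asymptotics.

Many functions fall under neither theory. In
\begin{equation}\label{example}
\int_0^\infty\frac{e^{-x}\,dx}{z-x}+\frac1{\sqrt{z^2+1}}
\end{equation}
Stieltjes' theorem covers the first term and Stahl's the second, but we know of no theorem which covers the sum. The same situation is typical for solutions of differential equations with an irregular singularity at $\infty$ and other singularities in the finite plane. The difficulty is that most zeros of $Q_n$ escape to infinity. Convergence at a fixed point is decided by the remaining $o(n)$ zeros, which are invisible to $n$th root asymptotics, even after rescaling as in \cite{GR}. Our purpose is to obtain a Stahl theorem for such divergent series.

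\begin{definition}\label{class}
Let $E\subset\C$ be a closed polar set, possibly unbounded, and let $R\ge1$. A function $f$ holomorphic in $\{|z|>R\}\setminus\R$ belongs to the class $\mathcal S(E)$ if:
\begin{itemize}
\item[a)] $f=\widehat\sigma+g$, where $g$ is holomorphic in $\{|z|>R\}\cup\{\infty\}$, $g(\infty)=0$, and $\sigma$ is a complex measure on $\R\setminus[-R,R]$, possibly zero, with finite moments and such that
\begin{equation}\label{sector}
\Re\big(\gamma\,(\operatorname{sign}x)^{\varepsilon}\,d\sigma(x)\big)\ge d|\sigma|(x)\qquad\text{for some }\gamma\in\C,\ \varepsilon\in\{0,1\};
\end{equation}
\item[b)] the germs of $f$ can be continued meromorphically along every path in $\C\setminus E$, and they are not all germs of one single-valued function in $\C\setminus E$;
\item[c)] either $\supp(\sigma)$ is contained in a half line, or $f$ is real, that is, $f(\overline z)=\overline{f(z)}$.
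\end{itemize}
\end{definition}

Such a function has an asymptotic expansion \eqref{series}, from which $\pi_n$ is formed. Condition \eqref{sector} only concerns the jump of $f$ near infinity. It holds, after increasing $R$, whenever the argument of the jump has a limit along each ray which carries it. Nothing is assumed about the position or the nature of the singularities in $E$.

With $f$ we associate the positive measure
\[
ds=d|\sigma|+dx|_{[-R,R]},
\]
its orthonormal polynomials $p_k$, and the quantities
\[
K_n(z)=\sum_{k=0}^n|p_k(z)|^2,\qquad \lambda_n=\tfrac12\log K_n(i).
\]
We say that $s$ is determinate if its Hamburger moment problem is. In that case $\lambda_n\to\infty$; otherwise $(K_n)$ is locally bounded in $\C$ (see \cite[Chapter 2]{Akh}). By Carleman's criterion, $s$ is determinate if $\sigma$ has density $\mathcal O(\exp(-\delta|x|^\kappa))$ with $\delta>0$ and $\kappa\ge1$; on a half line $\kappa\ge1/2$ suffices. We will see in Lemma \ref{martin} that in the determinate case the limit
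\begin{equation}\label{defM}
M(z)=\lim_{n\to\infty}\frac{\log K_n(z)}{2\lambda_n},\qquad z\in\C\setminus\R,
\end{equation}
exists and extends to a subharmonic function in $\C$. It is the symmetric Martin function at $\infty$ for the complement of the essential support of $s$.

The first result provides the domain and the branch to be approximated.

\begin{theorem}\label{domain}
Let $f\in\mathcal S(E)$ and let $s$ be determinate. There exist a subharmonic function $\psi\ge0$ in $\C$, an open set $D$ with at most two components, and a closed polar set $Z\supset E$, such that:
\begin{itemize}
\item[i)] $\psi$ is positive and harmonic in $D$, and $\psi-M$ is bounded;
\item[ii)] for some constant $C$, the restriction of $f$ to $\{M>C\}\setminus Z$ extends to a single-valued meromorphic function $f_D$ in $D$;
\item[iii)] every point outside $D\cup Z$ has a neighborhood in which $\psi=|\varphi|$, where $\varphi$ is harmonic without critical points, and in which $\C\setminus D$ is the analytic arc $\{\varphi=0\}$. The continuations of $f_D$ from the two sides of this arc are different functions.
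\end{itemize}
\end{theorem}

Part iii) is Stahl's symmetry property, with $\psi$ in the role of the Green function. It implies that $\C\setminus D$ has area zero. Recall that $\varphi_n\to\varphi$ in capacity on a compact set $\mathcal K$ if the capacity of $\{z\in\mathcal K:|\varphi_n(z)-\varphi(z)|>\delta\}$ tends to zero for every $\delta>0$. Our main result is the following.

\begin{theorem}\label{converge}
Let $f\in\mathcal S(E)$.
\begin{itemize}
\item[i)] If $s$ is determinate, then $\pi_n\to f_D$ in capacity on each compact subset of $D$. More precisely,
\begin{equation}\label{rate}
\frac1{\lambda_n}\log|f_D-\pi_n|\longrightarrow-2\psi
\end{equation}
in capacity on each compact subset of $D$, and
\begin{equation}\label{zeros}
\frac1{\lambda_n}\sum_{Q_n(\zeta)=0}\delta_\zeta\longrightarrow\frac1{2\pi}\Delta\psi
\end{equation}
when tested against continuous functions with compact support in $\C$.
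\item[ii)] If $s$ is indeterminate, then every subsequence of $(\pi_n)$ has a further subsequence which converges, locally uniformly off a discrete set, to a function meromorphic in $\C$. No subsequence converges in capacity to a branch of $f$ on any disk.
\end{itemize}
\end{theorem}

When $\sigma=0$, the numbers $\lambda_n$ grow linearly, $\psi$ is a multiple of a Green function, and we recover Stahl's theorem. For the function \eqref{example}, $s$ is comparable with a shifted Laguerre measure. By Perron's formula \cite[Theorem 8.22.3]{Sze}, relation \eqref{rate} then reads
\[
|f_D-\pi_n|=\exp\big(-(4+o(1))\sqrt n\,\psi_1\big),
\]
where $\psi_1$ is the multiple of $\psi$ for which $\psi_1(z)-\Re\sqrt{-z}$ is bounded. In general, $\lambda_n$ is allowed to tend to infinity arbitrarily slowly.

For solutions of differential equations the hypotheses can be read off the equation.

\begin{theorem}\label{ode}
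Let $A(z)$ be a real rational matrix function, holomorphic at $\infty$, such that $A(\infty)$ has distinct real eigenvalues. Let $y=\sum_{\nu\ge0}y_\nu z^{-\nu}$ be a formal solution of $y'=A(z)y$ with real coefficients. Suppose that the series \eqref{series} is divergent and is a real rational expression in $z$, the components of $y$, and real algebraic functions holomorphic at $\infty$. Let $f$ denote its Borel sums in the upper and lower half planes. Then $f\in\mathcal S(E)$ for a finite set $E$, and $s$ is determinate. Consequently, the diagonal Pad\'e approximants converge in capacity in $D$ to the continuation $f_D$ of the Borel sums.
\end{theorem}

The proofs use several ideas from earlier work. S.P. Suetin \cite{Sue} showed that, for generic algebraic functions, Stahl's theorem follows from the maximum principle once the domain is known to exist; our final argument is of this kind. We construct $\psi$ by minimizing the Dirichlet integral of functions with disjoint supports, as in \cite{CL,CTV}. Equivalently, we construct a harmonic map into a tree \cite{GS}. Such maps of infinite energy were obtained by exhaustion in \cite{GW}. The uniqueness of $M$ is a form of a known property of Denjoy domains \cite{Ben}. What links these tools to divergent series is Lemma \ref{growth}, which controls the Pad\'e polynomials and their remainders on the scale $\lambda_n$.

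In Section \ref{aux} we study $M$ and prove Theorem \ref{domain}. Section \ref{main} contains the proofs of Theorems \ref{converge} and \ref{ode}, followed by remarks on the hypotheses.

\section{Proof of Theorem \ref{domain} and auxiliary results}\label{aux}

We write $B_r=\{|z|<r\}$ and $\C_\pm=\{\pm\Im z>0\}$. The following standard facts will be used without comment. A closed polar set does not separate a domain. It is removable for functions of the Sobolev class $W^{1,2}$, and for subharmonic functions which are locally bounded above or belong to $W^{1,2}_{\rm loc}$. A locally bounded subharmonic function $u$ belongs to $W^{1,2}_{\rm loc}$, the measure $\Delta u$ vanishes on polar sets, and $\int\nabla u\cdot\nabla v=-\int v\,d(\Delta u)$ for quasi-continuous $v\in W^{1,2}$ with compact support.

Let $f^\pm$ be the restrictions of $f$ to $\C_\pm$. Enlarging $E$, we may assume that it is symmetric with respect to $\R$ and contains $\pm R$ and the real poles of $f^\pm$. On a component of $\R\setminus E$ outside $[-R,R]$, the measure $\sigma$ has the analytic density $(f^--f^+)/(2\pi i)$. We call a component of $\R\setminus E$ a \emph{gap} if $s$ vanishes on it, and a \emph{band} otherwise. On a band, $s$ has a density whose logarithm is locally integrable. Throughout this section $s$ is determinate.

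\begin{lemma}\label{martin}
The limit \eqref{defM} exists locally uniformly in $\C\setminus\R$, and $\lambda_n^{-1}\log K_n$ is locally bounded above in $\C$ for large $n$. The function $M$ is subharmonic in $\C$, symmetric, positive and harmonic in $\C\setminus\R$ and across the gaps, and zero on the bands. For every $c>0$ the sets $\{M>c\}\cap\C_\pm$ are non-empty and connected. If $\supp(\sigma)$ lies in a half line, then $\{M>c\}\setminus E$ is connected.
\end{lemma}

\begin{proof}
By the Christoffel-Darboux formula,
\begin{equation}\label{CD}
\sum_{k=0}^np_k(z)p_k(t)=\frac{a_n(z)b_n(t)-b_n(z)a_n(t)}{z-t},
\end{equation}
where $a_n,b_n$ are real linear combinations of $p_n$ and $p_{n+1}$. Taking $t=\overline z$ gives
\[
K_n(z)=|a_n(z)|^2\,\frac{\Im(-b_n(z)/a_n(z))}{\Im z}.
\]
Thus $a_n$ has only real zeros and $-b_n/a_n$ maps $\C_+$ into itself. The right side of \eqref{CD} is unchanged when a matrix of $SL_2(\R)$ acts on $(a_n,b_n)$, so we may assume that $-b_n(i)/a_n(i)=i$. By Harnack's inequality,
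\begin{equation}\label{Ka}
\log K_n=2\log|a_n|+\mathcal O(1)\qquad\text{locally uniformly in }\C\setminus\R.
\end{equation}
For $t=-i$ the kernel \eqref{CD} equals $\overline{b_n(i)}\,(a_n+ib_n)(z)/(z+i)$. Its squared norm in $L^2(s)$ is $K_n(i)=|b_n(i)|^2$. Hence
\begin{equation}\label{L2}
\int\frac{a_n^2(x)+b_n^2(x)}{1+x^2}\,ds(x)=1.
\end{equation}

The functions $\lambda_n^{-1}\log|a_n|$ are harmonic in $\C_+$ and equal $1$ at $i$. Since $K_n\ge p_0^2$, they are bounded below by $o(1)$ on compact subsets of $\C_+$, and so they are locally bounded there. Both $|a_n(z)|$ and $K_n(z)$ increase with $|\Im z|$, because the polynomials involved have real zeros. This gives the local upper bounds in all of $\C$.

Let $u$ be the subharmonic $L^1_{\rm loc}$ limit of a subsequence of $\lambda_n^{-1}\log|a_n|$. It is non-negative, symmetric, non-decreasing in $|\Im z|$, and $u(i)=1$. By quasi-orthogonality $a_n$ has at most one zero in each gap, so $u$ is harmonic across the gaps. If $I$ is a compact subinterval of a band, \eqref{L2} shows that $\int_I\log^+|a_n|\,dx$ is bounded. Majorizing $\log|a_n|$ by its Poisson integral in the half disk with diameter $I$, we find that $u$ is at most a constant times the harmonic measure of the semicircle. Therefore $u=0$ on the bands, and $u$ is continuous outside $E$.

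Let $u_1,u_2$ be two such limits and put $v=u_1-u_2$. The Poisson representation in $\C_+$ gives $u_j(z)=\alpha_j|\Im z|+o(|z|)$ in every sector $|\Re z|\le C|\Im z|$. By monotonicity in $|\Im z|$, this holds uniformly in all directions. Say $\alpha_1\ge\alpha_2$. The positive and negative parts $v^\pm$ are subharmonic outside $E$ and locally bounded, so they extend to subharmonic functions in $\C$. We claim that one of them is constant.

If $\alpha_1>\alpha_2$, then $v^-=o(|z|)$ and $v^-$ is bounded on the imaginary axis. By the Phragm\'en-Lindel\"of principle it is bounded, hence constant. If $\alpha_1=\alpha_2$, both parts are $o(|z|)$. The claim then follows from the subharmonic form of the Denjoy-Carleman-Ahlfors theorem \cite[Chapter 8]{Hay}: two non-constant non-negative subharmonic functions in $\C$ whose product vanishes cannot both be $o(|z|)$.

Since $v(i)=0$, the constant is zero. So $v$ has one sign and vanishes at $i$, whence $v\equiv0$. Together with \eqref{Ka}, this proves that \eqref{defM} exists.

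Finally, monotonicity and Harnack's inequality give $\max_{\overline B_r}M\le CM(ir)$, and $M(x+ir)\ge M(ir)/C$ for $|x|\le r$. As $M$ is not constant, $M(ir)\to\infty$. Any two points of $\{M>c\}\cap\C_+$ can therefore be joined in this set by two vertical segments and a high horizontal one. If $\supp(\sigma)$ lies in a half line, Harnack's inequality also shows that $M\to\infty$ along the opposite half line, which connects the upper and lower parts.
\end{proof}

Let $X$ be the set of all germs obtained by continuing $f^\pm$ in $\C\setminus E$. It is an unbranched covering of $\C\setminus E$, with at least two and at most countably many sheets. It is connected unless $f^+$ and $f^-$ are not continuations of each other; in that case there are no gaps and $f$ is real. Over a point with $|z|>R$ outside $E$ and the bands, the germ of $f$ defines the \emph{principal} sheet. Over a band point with $|x|>R$, the germs of $f^\pm$ define two different sheets $b_\pm$.

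A \emph{configuration} is a function $h\ge0$ on $X$, of class $W^{1,2}$ over every bounded open subset of $\C\setminus E$, which has at most one non-zero value in almost every fiber. Over a disk in $\C\setminus E$ it is a family of functions $h_b$ indexed by the sheets. We put
\[
\psi=\sum_bh_b,\qquad \tau_b=2h_b-\psi,\qquad d(h,h')=\sum_b|h_b-h'_b|.
\]
Superscripts on $h$ are carried over to $\psi$ and $\tau_b$. The functions $\psi$ and $d(h,h')$ belong to $W^{1,2}_{\rm loc}(\C)$. For each $b$, almost everywhere
\begin{equation}\label{grad}
|\nabla\psi|^2=|\nabla\tau_b|^2=\sum_{c}|\nabla h_c|^2.
\end{equation}

Fix a smooth radial function $\chi$ with $0\le\chi\le1$, equal to $0$ in $B_{2R}$ and to $1$ outside $B_{3R}$. Let $h^0$ be the configuration equal to $\psi^0=\chi M$ on the principal sheet and to zero elsewhere. It is continuous on $X$ because $M$ vanishes on the bands. Over $\{|z|>3R\}\setminus E$ all the $\tau^0_b$ are superharmonic. Indeed, away from the bands they equal $\pm M$. Near a band point, $\tau^0_{b_\pm}$ are harmonic by reflection and the others equal $-M$.

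For $r>5R$, let $h^r$ minimize $\int_{B_r}|\nabla\psi|^2$ among the configurations which coincide with $h^0$ over $\{|z|>r\}$. A minimizer exists. In fact, by \eqref{grad} and Poincar\'e's inequality for $\psi-\psi^0$, a minimizing sequence is bounded in $W^{1,2}$ over $B_r$. A subsequence converges weakly and, by Rellich's theorem, almost everywhere on $X$, so its limit is a configuration.

\begin{lemma}\label{local}
The configuration $h^r$ is continuous over $B_r\setminus E$, and $q^r=(\partial\psi^r/\partial z)^2$ is holomorphic in $B_r\setminus E$. Let $V\subset B_r\setminus E$ be a domain which $\zeta=2\int\sqrt{q^r}\,dz$ maps conformally onto a rectangle with sides parallel to the axes (or any disk, if $q^r\equiv0$). Over $V$ there are two different sheets $b_1,b_2$ such that
\begin{equation}\label{flat}
h^r_{b_1}=\varphi^+,\qquad h^r_{b_2}=\varphi^-,\qquad h^r_b=0\quad(b\ne b_1,b_2),
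\end{equation}
where $\varphi=\Re\zeta+\mathrm{const}$. The minimizer is unique, $\psi^r$ is subharmonic in $B_r$, and $d(h^r,h^0)$ is subharmonic in $\{3R<|z|<r\}$.
\end{lemma}

\begin{proof}
We drop the superscript and work over a disk in $B_r\setminus E$. Fix a sheet $b$, a test function $\eta\ge0$, and $t>0$. Replacing $h_b$ with $(h_b-t\eta)^+$ gives a competitor. Letting $t\to0$ we obtain $\int\nabla h_b\cdot\nabla\eta\le0$, so $h_b$ is subharmonic. Another competitor is obtained replacing $h_b$ with $(\tau_b+t\eta)^+$ and every other $h_c$ with $(h_c-t\eta)^+$. This changes $\tau_b$ into $\tau_b+t\eta$, and \eqref{grad} shows that $\tau_b$ is superharmonic.

We may also compose $h$ with the diffeomorphisms $z\mapsto z+t\xi(z)$, where $\xi$ is a complex test function. The vanishing of the first variation means that $\int q\,(\partial\xi/\partial\overline z)=0$. By Weyl's lemma $q$ is holomorphic. Since $|\nabla\psi|^2=4|q|$, all the $h_b$ are locally Lipschitz.

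In the coordinate $\zeta=x_1+ix_2$ we have $(\partial\psi/\partial\zeta)^2=1/4$; that is, $\psi_{x_2}=0$ and $|\psi_{x_1}|=1$. By \eqref{grad} every $h_b$ depends only on $x_1$, and it is convex because it is subharmonic. Hence $\psi$ is convex with slopes $\pm1$. On an interval where $\psi>0$, a single sheet carries the non-zero value. If $\psi$ has a corner, the two sides cannot be carried by the same sheet $b$, for then $\tau_b=\psi$ would not be superharmonic. So the sheets differ and $\psi=0$ at the corner. This proves \eqref{flat}, which is obvious when $\psi$ has no corner or $q\equiv0$. It follows that $\psi$ is subharmonic outside a closed polar set, and hence in $B_r$.

Where \eqref{flat} holds, for any configuration $h'$ we have
\[
d(h,h')=\max\big(\varphi-\tau'_{b_1},\,-\varphi-\tau'_{b_2}\big),
\]
as one checks by considering which sheet carries $h'$. Therefore $d(h,h')$ is subharmonic in any open subset of $B_r$ over which all the $\tau'_b$ are superharmonic. The choice $h'=h^0$ gives the last assertion. If $h'$ is another minimizer, $d(h,h')$ is non-negative and subharmonic in $B_r$ with zero boundary values, so $h=h'$.
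\end{proof}

\begin{lemma}\label{apriori}
There is a constant $C_0$ such that, for all large $r$, the function $d=d(h^r,h^0)$ satisfies $\int|\nabla d|^2\le C_0$ and $d\le C_0$.
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $r$. On $\{|z|>R\}\setminus\R$, let $h_*$ be the value of $h^r$ on the principal sheet and put $v=2h_*-\psi^r-\psi^0$. There $d=|v|$, while $d=\psi^r$ in $B_{2R}$. By minimality and \eqref{grad},
\begin{equation}\label{compare}
0\ge\int_{B_r}\big(|\nabla\psi^r|^2-|\nabla\psi^0|^2\big)=\int|\nabla d|^2+2\int\nabla\psi^0\cdot\nabla v.
\end{equation}
Choose a smooth radial $\theta$ with $0\le\theta\le1$, equal to $1$ in $B_{4R}$ and to $0$ outside $B_{5R}$. We split $v$ into $(1-\theta)v$ and $\theta v$.

The symmetrization $\widetilde v(z)=(v(z)+v(\overline z))/2$ is of class $W^{1,2}$ across the real axis. On the bands in $B_r$ it equals $h^r_{b_+}+h^r_{b_-}-\psi^r$, which is non-positive because $b_+\ne b_-$. The measure $\Delta M$ is carried by the bands and $M$ is symmetric. Consequently,
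\begin{equation}\label{outer}
\int\nabla\psi^0\cdot\nabla\big((1-\theta)v\big)=-\int(1-\theta)\,\widetilde v\,d(\Delta M)\ge0.
\end{equation}

Let $\Omega_\pm=\{2R<|z|<5R\}\cap\C_\pm$. We claim that for some fixed $r_1\ge5R$ and all $r>r_1$,
\begin{equation}\label{poincare}
\|h_*\|_{W^{1,2}(\Omega_\pm)}\le C\,\|\nabla\psi^r\|_{L^2(B_{r_1})}.
\end{equation}
Suppose that $X$ is connected. Take a small closed disk $V\subset\Omega_\pm\setminus E$ and a smooth relatively compact domain $X'\subset X$ which contains the principal lift of $V$ and one other lift. In these two lifts $h^r$ vanishes on a set whose area is at least that of $V$. Poincar\'e's inequality on $X'$ then bounds $\|h_*\|_{L^2(V)}$ by the right side of \eqref{poincare}, and Poincar\'e's inequality on $\Omega_\pm$ gives the claim. If $X$ is not connected, $f$ is real and there are no gaps. By uniqueness $h^r$ is invariant under conjugation, so $h^r_{b_+}=h^r_{b_-}$ on the real axis. At most one of these values is non-zero, hence both vanish. Thus $h_*$ has zero trace on the real part of $\partial\Omega_\pm$, and \eqref{poincare} follows again.

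Let $m\ge0$ be the mean of $\psi^r$ over $B_{5R}$, and write $v=-m+\big((m-\psi^r)+2h_*-\psi^0\big)$. Notice that
\[
c:=-\int\nabla\psi^0\cdot\nabla\theta=\int\theta\,d(\Delta M)>0.
\]
Using \eqref{poincare} and Poincar\'e's inequality for $\psi^r-m$, we get
\[
\int\nabla\psi^0\cdot\nabla(\theta v)\ge cm-C\big(1+\|\nabla\psi^r\|_{L^2(B_{r_1})}\big).
\]
Since $|\nabla\psi^r|\le|\nabla d|+|\nabla\psi^0|$, this combines with \eqref{compare} and \eqref{outer} to give
\[
\|\nabla d\|_{L^2}^2+2cm\le C\,(1+\|\nabla d\|_{L^2}).
\]
Hence $\|\nabla d\|_{L^2}$ and $m$ are bounded. As $\psi^r$ is subharmonic, it is bounded near $\overline B_{4R}$, and so is $d\le\psi^r+\psi^0$. In $\{4R<|z|<r\}$ the bound follows from the maximum principle, because $d$ is subharmonic and has zero trace on $|z|=r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{domain}]
By Lemma \ref{apriori} the holomorphic functions $q^r$ are bounded in $L^1_{\rm loc}(\C)$, and $|\psi^r-\psi^0|\le C_0$. Along a sequence $r\to\infty$ we thus have $q^r\to q$ and $\psi^r\to\psi$ locally uniformly in $\C\setminus E$. The function $\psi$ extends to a subharmonic function in $\C$ and $\psi-M$ is bounded. In particular, $\psi$ is not constant and $q\not\equiv0$. Put
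\[
Z=E\cup\{q=0\},\qquad D=\{z\in\C\setminus E:\psi(z)>0\}.
\]
Near a point outside $Z$, formula \eqref{flat} holds in a fixed disk for all large $r$. In the limit $\psi=|\varphi|$, with $\varphi$ harmonic and $|\nabla\varphi|^2=4|q|>0$. It follows that $\psi$ is harmonic in $D$.

Take $C_1>C_0$ larger than the maximum of $M$ on $\overline B_{3R}$, and let $G=\{M>C_1\}\setminus E$. On $G$ we have $d(h^r,h^0)\le C_0<\psi^0$. Therefore $G\subset D$, and over $G$ the configuration $h^r$ is carried by the principal sheet.

If $D'$ is a component of $D$, the function equal to $\psi$ in $D'$ and to zero in the rest of $\C\setminus E$ extends to a non-constant subharmonic function in $\C$. It is unbounded, so $D'$ meets $G$. By Lemma \ref{martin}, either $D$ is connected, or $f$ is real and $D$ has two components $D^\pm\supset G\cap\C_\pm$.

Consider a path in $D$ which starts in $G$. For large $r$ we have $\psi^r>0$ on it, and the points of $X$ over the path where $h^r>0$ form a continuous lift. This lift starts on the principal sheet, so it is the continuation of $f$ along the path. Its end point is the only point of its fiber where $h^r>0$. Hence the continuation depends only on the end point of the path, and this defines $f_D$. Finally, take two points on opposite sides of an arc $\{\varphi=0\}$. For large $r$, the germs of $f_D$ at these points lie on the two different sheets in \eqref{flat}. This completes iii).
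\end{proof}

\section{Proof of Theorem \ref{converge}}\label{main}

Define the linear functional
\[
\mathcal L(F)=\int F\,d\sigma+\frac1{2\pi i}\oint_{|t|=2R}F(t)g(t)\,dt.
\]
Then $c_\nu=\mathcal L(t^\nu)$, and $f(z)=\mathcal L(1/(z-t))$ in $\Omega=\{|z|>2R\}\setminus\R$. The definition of $P_n,Q_n$ amounts to
\begin{equation}\label{ortog}
\mathcal L(t^\nu Q_n)=0,\quad0\le\nu<n-\ell,\qquad P_n(z)=\mathcal L\Big(\frac{Q_n(z)-Q_n(t)}{z-t}\Big).
\end{equation}
Consequently, for every polynomial $T$ with $\deg T\le n-\ell$,
\begin{equation}\label{resto}
T(z)\,(Q_nf-P_n)(z)=\mathcal L\Big(\frac{T(t)Q_n(t)}{z-t}\Big),\qquad z\in\Omega.
\end{equation}
We normalize by $\max_{\overline B_{3R}}|Q_n|=1$. Fix an integer $J>\ell$ with the parity of $\varepsilon$ in \eqref{sector}. The next lemma does not assume determinacy.

\begin{lemma}\label{growth}
Let $H_n(r)=\max_{\overline B_r}K_{n-J}^{1/2}$, $n\ge J$. For $r\ge3R$ we have
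\begin{equation}\label{boundQ}
|Q_n(z)|\le C_r\,K_{n-J}(z)^{1/2},\qquad|P_n(z)|\le C_r\,H_n(r+2),\qquad|z|\le r,
\end{equation}
and
\begin{equation}\label{boundR}
|(Q_nf-P_n)(z)|\le C(z)\,\frac{H_n(3R)}{K_{n-J}(z)^{1/2}},\qquad z\in\Omega.
\end{equation}
The constants do not depend on $n$, and $C(z)$ is locally bounded in $\Omega$.
\end{lemma}

\begin{proof}
Norms are taken in $L^2(|\sigma|)$. Write $Q_n=t^JW+W_0$ with $\deg W_0<J$. By Cauchy's estimates, the coefficients of $W_0$ and the maximum of $|W|$ on $\overline B_{3R}$ are bounded. The polynomial $W^*(t)=\overline{W(\overline t)}$ has degree less than $n-\ell$, so \eqref{ortog} gives
\[
0=\mathcal L(Q_nW^*)=\int x^J|W|^2\,d\sigma+\int W_0\overline W\,d\sigma+\mathcal O(1).
\]
Multiply by $\gamma$ and take real parts. From \eqref{sector} and $|x|\ge1$ we obtain $\|W\|^2\le C(1+\|W\|)$. Thus $W$ is bounded in $L^2(s)$, and $|W(z)|\le CK_{n-J}(z)^{1/2}$. Since $K_{n-J}\ge p_0^2$, the estimate for $Q_n$ follows.

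We also get $\int|Q_n|\,d|\sigma|\le C$. The difference quotient in \eqref{ortog} is at most $C\max_{\overline B_{r+2}}|Q_n|$ for $|t|\le r+1$, and at most $|Q_n(z)|+|Q_n(t)|$ otherwise. This proves the estimate for $P_n$.

Fix $z\in\Omega$ and let $H=H_n(3R)$. Choose a polynomial $k$ of degree at most $n-J$ with norm $1$ in $L^2(s)$ and $|k(z)|=K_{n-J}(z)^{1/2}$. Then $|k|\le H$ on $\overline B_{3R}$. Write $k=t^JT+T_0$ with $\deg T_0<J$. The coefficients of $T_0$, the maximum of $|T|$ on $\overline B_{3R}$, and the norms $\|T\|\le\|x^JT\|$ are all at most $CH$. Hence
\[
\int|TQ_n|\,d|\sigma|\le\|x^JT\|\,\|W\|+\|T\|\,\|W_0\|\le CH.
\]
Apply \eqref{resto} with this $T$ and with the constant polynomial $1$. We find that
\[
|T(z)(Q_nf-P_n)(z)|\le C(z)H,\qquad|(Q_nf-P_n)(z)|\le C(z).
\]
Since $|T_0(z)|\le C(z)H$, these imply $|k(z)(Q_nf-P_n)(z)|\le C(z)H$, which is \eqref{boundR}.
\end{proof}

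\begin{proof}[Proof of Theorem \ref{converge}]
We begin with ii). If $s$ is indeterminate, \eqref{boundQ} shows that $(P_n)$ and $(Q_n)$ are normal families in $\C$. Along a subsequence they converge to entire functions $P,Q$, and $Q\not\equiv0$ by the normalization. So $\pi_n\to P/Q$ off the zeros of $Q$. Suppose that $P/Q$ coincided with a branch of $f$ on a disk. By continuation it would coincide with $f^+$ or $f^-$. It would then coincide with both, because either $X$ is connected or $f,P,Q$ are real. This contradicts b) in Definition \ref{class}.

Now let $s$ be determinate and put $\mu_n=\lambda_{n-J}$. Let $F$ be the meromorphic function on $X$ which assigns to each germ its value. By \eqref{boundQ} and Lemma \ref{martin}, every sequence of indices has a subsequence along which
\[
\frac{\log(|P_n|+|Q_n|)}{\mu_n}\to U,\qquad\frac{\log|Q_n|}{\mu_n}\to U_Q,\qquad\frac{\log|Q_nF-P_n|}{\mu_n}\to u
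\]
in $L^1_{\rm loc}$. Here $U,U_Q$ are subharmonic in $\C$, and not identically $-\infty$ due to the normalization. The function $u$ is subharmonic on $X$; for the moment we allow convergence to $-\infty$ on a component. The poles of $F$ are harmless, since locally they are removed by a factor independent of $n$.

Denote by $u_b$ the restriction of $u$ to a local sheet $b$, and by $u_D$ its restriction to the branch $f_D$. For two different branches $f_1,f_2$, the quantities $|P_n|+|Q_n|$ and $|Q_nf_1-P_n|+|Q_nf_2-P_n|$ are locally comparable off a discrete set. The same is true of $|P_n|+|Q_n|$ and $|Q_n|+|Q_nf_1-P_n|$. Therefore
\begin{equation}\label{max}
U=\max(u_{b_1},u_{b_2})\quad(b_1\ne b_2),\qquad U=\max(U_Q,u_b).
\end{equation}
Lemmas \ref{growth} and \ref{martin} give $U_Q\le M$, and $u\le C-M$ on the principal sheet over $\Omega$. Using \eqref{max}, the sub-mean value property, and the maximum principle in $B_{3R}$, we deduce that
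\begin{equation}\label{infinity}
U\le M+C\quad\text{in }\C,\qquad u_D\le C-M\quad\text{in }G,
\end{equation}
where $G$ is the set introduced in the proof of Theorem \ref{domain}.

Consider the subharmonic function
\[
w=\max(u_D+\psi,\ U-\psi)\qquad\text{in }D.
\]
Take a small disk centered on one of the arcs of Theorem \ref{domain}. Let $b_1,b_2$ be the sheets of $f_D$ on the sides $\varphi>0$ and $\varphi<0$, respectively. By \eqref{max}, on both sides
\begin{equation}\label{across}
w=\max(u_{b_1}+\varphi,\ u_{b_2}-\varphi).
\end{equation}
Thus $w$ extends subharmonically to $\C\setminus Z$. It is bounded above: on $G$ this follows from \eqref{infinity} and the boundedness of $\psi-M$, and outside $G$ from $w\le U+\psi\le2M+C$. Since $Z$ is polar, $w$ is a constant $c$. This constant is finite because $w\ge U-\psi$.

By the maximum principle, on each component of $D$ each of the functions $u_D+\psi$ and $U-\psi$ is either identically $c$ or everywhere less than $c$. At least one of them is identically $c$. Let $D_1,D_2$ be the components, possibly equal, on the sides $\varphi>0$ and $\varphi<0$ of an arc. We claim that
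\begin{equation}\label{switch}
u_D+\psi\equiv c\ \text{ in }D_1\qquad\Longleftrightarrow\qquad U-\psi\equiv c\ \text{ in }D_2.
\end{equation}
By \eqref{across} and the maximum principle, the left statement means that $u_{b_1}+\varphi\equiv c$ in the whole disk. In turn, this is equivalent to $u_{b_1}=c+\psi$ on the side $\varphi<0$. On that side $u_{b_2}\le c-\psi<c+\psi$, so by \eqref{max} the last equality is equivalent to $U=c+\psi$. The claim follows.

Suppose that $D$ is connected. There is at least one arc, since otherwise $\psi$ would be a non-constant non-negative harmonic function in $\C$. Then \eqref{switch} shows that both functions equal $c$. Suppose that $D$ has two components $D^\pm$. Some arc separates them, because $\C\setminus Z$ is connected. In this case $f,P_n,Q_n$ are real, so $U$ is symmetric; so is $\psi$, by the uniqueness in Lemma \ref{local}. Hence $U-\psi\equiv c$ holds in $D^+$ if and only if it holds in $D^-$. Applying \eqref{switch} to $\varphi$ and to $-\varphi$, we see again that both functions equal $c$ on both components. In all cases
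\[
u_D=c-\psi,\qquad U_Q=U=c+\psi\qquad\text{in }D,
\]
where $U_Q=U$ follows from \eqref{max} and $u_D<U$.

The complement of $D$ has area zero, so $U_Q=c+\psi$ in $\C$. Taking Laplacians we obtain \eqref{zeros} with $\mu_n$ in place of $\lambda_n$. Subharmonic functions which converge in $L^1_{\rm loc}$ to a harmonic function converge to it in capacity on compact sets. Indeed, their Riesz masses tend to zero locally, and the assertion follows from the Riesz decomposition. Applying this to $\mu_n^{-1}\log|Q_nf_D-P_n|$ and to $\mu_n^{-1}\log|Q_n|$ in $D$, and subtracting, we obtain \eqref{rate} with $\mu_n$ in place of $\lambda_n$. Neither limit depends on $c$ or on the subsequence, so both relations hold along the full sequence.

Finally, what we have proved is valid for $J$ and for $J+2$, with the same $\psi$. Hence $\lambda_{n-J}/\lambda_{n-J-2}\to1$. As $(\lambda_n)$ is increasing, $\mu_n/\lambda_n\to1$, and the proof is complete.
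\end{proof}

\begin{proof}[Proof of Theorem \ref{ode}]
We use the classical theory of systems of Poincar\'e rank one with distinct eigenvalues (see \cite{Bal}). There is a formal fundamental matrix $\widehat Y(z)z^\Theta e^{\Lambda z}$, where $\widehat Y$ is a power series in $1/z$ and $\Lambda,\Theta$ are diagonal. Under our assumptions all three are real. The series $\widehat Y$ is Borel summable in all non-real directions. Its sums $Y^\pm$ yield true fundamental matrices, and have the expansion $\widehat Y$ in sectors which contain the closed upper and lower half planes near $\infty$. Borel summation respects sums and products, and extends ordinary summation.

The series $y$ is a multiple of a column of the formal fundamental matrix. Its sums $y^\pm$ solve the system, so they continue along all paths which avoid the poles of $A$. Let $E$ consist of these poles and of the singular points of the algebraic functions involved. Then $f^\pm$ continue meromorphically along all paths in $\C\setminus E$, and $f$ is real.

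As $x\to+\infty$, the solution $y^--y^+$ decreases faster than any power of $x$. It is therefore a combination of those columns of $Y^+x^\Theta e^{\Lambda x}$ which correspond to negative eigenvalues. Substituting in the rational expression, we see that $f^--f^+$ is a fraction whose denominator is asymptotic to a non-zero multiple of a power of $x$. Its numerator is a finite sum of terms $e^{\alpha x}x^\beta F(x)$, where $\alpha<0$, $\beta\in\R$, and $F$ is a Borel sum. Group the terms with the same $\alpha$ and the same $\beta$ modulo $1$. A Borel sum with zero expansion vanishes identically. Consequently, either $f^--f^+\equiv0$ near $+\infty$, or
\[
(f^--f^+)(x)=C\,x^\beta e^{\alpha x}(1+o(1)),\qquad C\ne0,\quad\alpha<0,\quad\beta\in\R.
\]
The same argument applies as $x\to-\infty$.

For large $R$, the real measure $d\sigma=(f^--f^+)\,dx/(2\pi i)$ on $|x|>R$ thus has constant sign on each ray, and \eqref{sector} holds. The function $g=f-\widehat\sigma$ has no jump for $|x|>R$ and tends to zero at $\infty$, which gives a). The density of $\sigma$ decreases exponentially, so $s$ is determinate. Since \eqref{series} diverges, $\sigma\ne0$. Hence $f^+$ and $f^-$ differ on a ray, which completes b).
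\end{proof}

\begin{remark}
When $E$ is finite, $q=(\partial\psi/\partial z)^2$ is a rational function. Indeed, it is locally integrable, so its singularities in $\C$ are at most simple poles. It is bounded near $\infty$ by Caccioppoli's inequality, since $\psi=\mathcal O(|z|)$. The arcs in Theorem \ref{domain} are then trajectories of the rational quadratic differential $-q\,dz^2$, as in Stahl's theory, but some of them may end at the interpolation point.
\end{remark}

\begin{remark}
Some restriction on the geometry of the jump is necessary, even for the mildest factorial divergence. Let $F(z)=\int_0^\infty(z-x)^{-1}\exp(-x^{1/3})\,dx$ and $f(z)=F(z^3)$. The function $f$ continues along all paths in $\C\setminus\{0\}$, its coefficients satisfy $|c_\nu|\le3\,\nu!$, and its jump lies on three rays. Its diagonal Pad\'e approximants are those of $F$ evaluated at $z^3$. The measure associated with $F$ is indeterminate by Krein's criterion. By Theorem \ref{converge} ii), all limit functions are meromorphic in $\C$, so none of them is a branch of $f$. We have not determined what happens for general configurations of rays or for oscillating jumps, and we have not treated Hermite-Pad\'e approximants of several functions.
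\end{remark}

\end{document}
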